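\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Corollary}[Proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Example}[Proposition]{Example}
\newtheorem{Remark}[Proposition]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\hn}{\hat\nabla}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Scalar Curvature Rigidity of Spherical Caps and Punctured Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
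\subjclass[2020]{53C21; 53C24; 53C27}

\begin{abstract}
We prove that Llarull's rigidity theorem holds on every open spherical cap larger than a hemisphere, with no completeness assumption and no boundary condition. On the open hemisphere the same hypotheses force constant curvature. For $n\ge3$, we also obtain rigidity of $S^n\setminus\Sigma$ whenever $\Sigma$ is a compact subset of a closed hemisphere with finite $(n-3)$-dimensional Hausdorff measure. In particular, any $n+1$ points may be removed. The hemisphere and the exponent $n-3$ are both optimal. Gromov's conjecture that an arbitrary finite set may be removed turns out to be false in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $g_0$ be the round metric of curvature $1$ on $S^n$. By a theorem of Llarull \cite{Llarull}, no other metric $g$ on $S^n$ satisfies both $g\ge g_0$ and $R_g\ge n(n-1)$, where $R_g$ is the scalar curvature. This paper is about how much of the sphere can be discarded without losing this property, when nothing is assumed about $g$ near the discarded set.

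The question is due to Gromov \cite[Section~3.9]{Gromov}. His conjecture, as recorded in \cite{BBHW}, is that any finite set can be removed. For two antipodal points he outlined a proof by $\mu$-bubbles. That case was established for $n=3$ by Hu, Liu, and Shi \cite{HLS} and by Hirsch, Kazaras, Khuri, and Zhang \cite{HKKZ}, and for all $n\geq3$ by B\"ar, Brendle, Hanke, and Wang \cite{BBHW} and by Wang and Xie \cite{WX1}. These proofs depend on the warped product structure of the twice punctured sphere. Other sets have been treated for metrics that are uniformly equivalent to a smooth metric across the removed set. Under this assumption, Chu, Lee, and Zhu \cite{CLZ} removed finite sets, and Wang and Xie \cite{WX2} removed certain complexes of codimension at least $\frac n2+1$. The problem without this assumption is listed as open in \cite{WX2}.

We write $\ell\colon S^n\to\R$ for the last coordinate function on $S^n\subset\R^{n+1}$, and $U_\rho=\{\ell>\cos\rho\}$ for the open cap of radius $\rho$. All metrics are smooth, and none is assumed to be complete. We first show that almost half of the sphere can be discarded.

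\begin{theorem}\label{caps}
Let $n\ge2$ and $\frac\pi2\le\rho\le\pi$. Let $(\Omega,g)$ be a connected Riemannian spin $n$-manifold without boundary such that $R_g\ge n(n-1)$. Let $\Phi\colon(\Omega,g)\to(U_\rho,g_0)$ be a smooth, proper, $1$-Lipschitz map of non-zero degree.
\begin{itemize}
\item If $\rho=\frac\pi2$, then $g$ has constant sectional curvature $1$.
\item If $\rho>\frac\pi2$, then $\Phi$ is a Riemannian isometry.
\end{itemize}
\end{theorem}

Lott's comparison theorem \cite{Lott} also covers the hemisphere, but it requires a mean convex boundary. The results of \cite{BM,BMN} on Min-Oo's conjecture concern a different problem, in which boundary data are prescribed and the inequality $g\ge g_0$ is absent.

\begin{Example}
For $\rho=\frac\pi2$ the map $\Phi$ need not be an isometry. Let $(r,\phi)$ be polar coordinates in the plane of the last two coordinates of $\R^{n+1}$. For each $a>0$, the metric $g_0+a\,r^2d\phi^2$ on $U_{\pi/2}$ has constant curvature $1$ and dominates $g_0$ (cf.\ the examples in \cite{BBHW,WX2}).
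\end{Example}

Our second result extends the theorem on two antipodal punctures.

\begin{theorem}\label{punctures}
Let $n\ge3$, and let $\Sigma$ be a compact subset of a closed hemisphere of $S^n$ with $\cH^{n-3}(\Sigma)<\infty$. Let $(\Omega,g)$ be a connected Riemannian spin $n$-manifold without boundary such that $R_g\ge n(n-1)$. Then every smooth, proper, $1$-Lipschitz map $\Phi\colon(\Omega,g)\to(S^n\setminus\Sigma,g_0)$ of non-zero degree is a Riemannian isometry.
\end{theorem}

\begin{Example}
Theorem~\ref{punctures} applies to every finite subset of a closed hemisphere. Any $n$ points of $S^n$ lie on an equator, so any $n+1$ points lie in a closed hemisphere. Hence Gromov's conjecture holds for up to $n+1$ punctures in arbitrary position.
\end{Example}

Finally, we show that these statements are sharp.

\begin{theorem}\label{counter}
\leavevmode
\begin{enumerate}
\item[(i)] Let $n\ge2$ and $0<\rho<\frac\pi2$. There are a finite set $\Sigma\subset S^n\setminus\overline{U}_\rho$ and a metric $g$ on $S^n\setminus\Sigma$ such that $g>g_0$ and $R_g>n(n-1)$.
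\item[(ii)] Let $n\ge3$ and $d>n-3$. There are a compact set $\Sigma\subset\{\ell\le0\}$ with $\cH^d(\Sigma)=0$ and a metric $g$ on $S^n\setminus\Sigma$ such that $g\ge g_0$ and $R_g\ge n(n-1)$, and both inequalities are strict on a non-empty open set.
\end{enumerate}
\end{theorem}

Part (i) disproves the conjecture for general finite sets. It also shows that Theorem~\ref{caps} fails for every $\rho<\frac\pi2$, and that the hemisphere in Theorem~\ref{punctures} cannot be replaced by any larger cap, even for finite $\Sigma$. Part (ii) shows that the exponent $n-3$ cannot be raised.

\begin{Remark}
We do not classify all removable sets, and we do not determine the least number of punctures for which rigidity fails. We also keep the spin hypothesis, which is automatic for metrics on open subsets of $S^n$. For closed manifolds, this hypothesis was recently removed by Wang, Wang, Xie, and Zhu \cite{WWXZ}.
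\end{Remark}

The proofs of Theorems~\ref{caps} and~\ref{punctures} use a Dirac operator with a potential, as in \cite{CZ,BBHW}. The twisting connection comes from a conformal metric $w^{-2}g_0$ on the target. Wang and Xie \cite{WX3} used operators of this type when the conformal metric has non-negative curvature operator, and they estimated the curvature and the potential separately. Our basic choice is $w=\ell$, for which $w^{-2}g_0$ is the hyperbolic metric on the hemisphere. Separate estimates are then of no use, but the sum of all terms is a sum of products of commuting non-negative operators (Lemma~\ref{curvature}). The potential blows up at the equator, and this takes the place of a hypothesis on the boundary. A parallel spinor is obtained by a limiting argument modeled on \cite{BBHW,WX1}.

This gives rigidity over a domain close to a hemisphere. To reach the rest of the target, we prove a unique continuation property for the tensor $g-\Phi^*g_0$ (Lemma~\ref{continuation}). We combine it with Riesz potentials whose Hessians have positive trace on hyperplanes. Such potentials are familiar from the work of Harvey and Lawson \cite{HL} on removable singularities.

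\section{Proof of Theorem~\ref{caps}}

We identify symmetric bilinear forms with endomorphisms. For such a form $B$ on an $n$-dimensional Euclidean space, $|B|$ denotes the operator norm and $\lambda(B)$ denotes the sum of the $n-1$ smallest eigenvalues. Equivalently, $\lambda(B)$ is the smallest eigenvalue of $(\tr B)\,\id-B$. The function $\lambda$ is monotone, concave, and positively homogeneous. For a function $w$ on $S^n$ we put
\[
Lw=\nabla^2w+w\,g_0.
\]
Note that $L\ell=0$ and $\ell^2+|\nabla\ell|^2=1$.

\begin{Definition}
A function $w\in C^\infty(S^n)$ is \emph{admissible} if $0$ is a regular value of $w$, the set $\{w\ge0\}$ is diffeomorphic to a closed ball, and
\begin{equation}\label{admissible}
n\,w\,|Lw|^2\le\lambda(Lw)\,\big(w^2+|\nabla w|^2\big)\qquad\text{on }\{w>0\}.
\end{equation}
\end{Definition}

The function $\ell$ is admissible. If $v\in C^\infty(S^n)$ satisfies $\lambda(Lv)>0$, then $\ell+av$ is admissible for all small $a>0$, because the left-hand side of \eqref{admissible} is $O(a^2)$ and the right-hand side is at least a positive multiple of $a$.

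\begin{Proposition}\label{key}
Let $n\geq2$, let $w$ be admissible, and let $D=\{w>0\}$. Let $(\Omega,g)$ be a connected Riemannian spin $n$-manifold without boundary with $R_g\ge n(n-1)$, and let $\Phi\colon\Omega\to D$ be smooth, proper, $1$-Lipschitz, and of non-zero degree.
\begin{itemize}
\item If $Lw=0$, then $g$ has constant sectional curvature $1$.
\item If $\lambda(Lw)>0$ on $D$, then $\Phi$ is an isometry.
\end{itemize}
\end{Proposition}

We prove Proposition~\ref{key} in the next two subsections. Functions and tensors on the sphere are differentiated with respect to $g_0$ and then composed with $\Phi$; we omit $\Phi$ from the notation.

\subsection{A modified connection}

Let $E=\Phi^*TS^n$, and let $S=S^+\oplus S^-$ be the complex spinor bundle of $T\Omega\oplus E$, with its natural connection $\nabla$. It has rank $2^n$. For $X\in T\Omega$ let $c(X)$ be Clifford multiplication by $X$. For $\xi\in E$ let $b(\xi)$ be $\sqrt{-1}$ times Clifford multiplication by $\xi$. Then $c(X)$ is skew-adjoint, $b(\xi)$ is self-adjoint, and
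\[
c(X)^2=-|X|^2,\qquad b(\xi)^2=|\xi|^2,\qquad c(X)b(\xi)=-b(\xi)c(X).
\]
Given an orthonormal basis $e_1,\dots,e_n$ of $T_p\Omega$, we write
\[
f_i=d\Phi(e_i),\qquad c_i=c(e_i),\qquad b_i=b(f_i),\qquad y_i=1-b_ic_i.
\]

For pointwise calculations we choose the basis so that $f_i=\mu_i\bar e_i$, where $\bar e_1,\dots,\bar e_n$ is an orthonormal basis of $E_p$ and $0\le\mu_i\le1$. The endomorphisms $\sigma_i=b(\bar e_i)c_i$ are commuting self-adjoint involutions. Hence the $y_i=1-\mu_i\sigma_i$ commute and satisfy $1-\mu_i\le y_i\le2$. Moreover, $y_i$ commutes with $c_j$ and $b(\bar e_j)$ for $j\ne i$. For an endomorphism $B$ of $E_p$, we define
\begin{equation}\label{NQ}
N=\sum_iy_i,\qquad Q=\sum_{i\ne j}y_iy_j,\qquad Z(B)=\sum_ib(Bf_i)c_i,\qquad T(B)=\sum_{i\ne j}b(Bf_i)c_iy_j.
\end{equation}
Sums over $i\ne j$ run over ordered pairs. An inequality $A\ge A'$ between endomorphisms of $S$ means that $\re\langle As,s\rangle\ge\re\langle A's,s\rangle$ for all $s$. Thus
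\begin{equation}\label{basic}
0\le N\le 2n,\qquad Q\ge0,\qquad T(\id)=(n-1)N-Q\le(n-1)N.
\end{equation}

Let $W>0$ and $q\ge0$ be smooth functions on an open subset of $S^n$, and let $V=-W^{-1}\nabla W$. Over the preimage of this subset we define
\begin{equation}\label{connection}
\hn_X=\nabla_X+A(X),\qquad A(X)=\tfrac12\,b(V)\big((1+q)\,c(X)-b(d\Phi(X))\big).
\end{equation}
This connection preserves $S^\pm$. Let $\hat R_{ij}=\hat R(e_i,e_j)$ be its curvature, and put
\[
\hat\cD=\sum_ic_i\hn_{e_i},\qquad\cR=\frac12\sum_{i\ne j}c_ic_j\hat R_{ij}.
\]
We denote by $F_{ij}=\frac14\sum_{k,l}\langle \mathrm{Rm}_g(e_i,e_j)e_k,e_l\rangle c_kc_l$ the part of the curvature of $\nabla$ that comes from $T\Omega$. Recall that $\frac12\sum_{i\ne j}c_ic_jF_{ij}=\frac14R_g$, and that $g$ has constant curvature $1$ exactly when $F_{ij}=-\frac12c_ic_j$ for all $i\ne j$ (see \cite[Chapter~II]{LM}).

\begin{Lemma}\label{curvature}
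Let $\kappa=1+|V|^2$ and $B=W^{-1}LW$, and define $\Gamma\xi=q\,\nabla^2W(\xi)+dq(\xi)\nabla W$. Then
\begin{equation}\label{cR}
\begin{split}
4\cR={}&R_g-n(n-1)+\kappa Q+2T(B)\\
&+2(n-1)\big(q|V|^2N+W^{-1}Z(\Gamma)\big)+n(n-1)q^2|V|^2.
\end{split}
\end{equation}
If $q=0$ and $LW=0$, then for $i\ne j$
\begin{equation}\label{static}
\hat R_{ij}=F_{ij}+\tfrac12c_ic_j-\tfrac\kappa2\,c_ic_jy_iy_j.
\end{equation}
\end{Lemma}

\begin{proof}
Let $a_i=c_i-b_i=c_iy_i$ and $\hat a_i=a_i+qc_i$, so that $A(e_i)=\frac12b(V)\hat a_i$. For $i\ne j$ we have
\[
\hat a_i\hat a_j=-\hat a_j\hat a_i=c_ic_j(y_i+q)(y_j+q),\qquad \hat a_i\,b(V)=-b(V)\hat a_i-2\langle V,f_i\rangle.
\]
Consequently,
\[
[A(e_i),A(e_j)]=-\tfrac12|V|^2\hat a_i\hat a_j-\tfrac12\langle V,f_i\rangle b(V)\hat a_j+\tfrac12\langle V,f_j\rangle b(V)\hat a_i.
\]
Next, $\nabla_{f_i}V-\langle V,f_i\rangle V=-W^{-1}\nabla^2W(f_i)=f_i-Bf_i$. The curvature of $\nabla$ is $F_{ij}+\frac12b_ib_j$. The Hessian of $\Phi$ is symmetric and does not contribute to $\hat R$. Therefore
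\begin{align*}
\hat R_{ij}={}&F_{ij}+\tfrac12b_ib_j-\tfrac12|V|^2\hat a_i\hat a_j+\tfrac12\big(b(f_i-Bf_i)\hat a_j+dq(f_i)b(V)c_j\big)\\
&-\tfrac12\big(b(f_j-Bf_j)\hat a_i+dq(f_j)b(V)c_i\big).
\end{align*}
We insert $c_ic_j=a_ia_j+b_ia_j-b_ja_i+b_ib_j$ and $q(f_i-Bf_i)+dq(f_i)V=-W^{-1}\Gamma f_i$. This gives
\begin{align*}
\hat R_{ij}={}&F_{ij}+\tfrac12c_ic_j-\tfrac\kappa2c_ic_jy_iy_j-\tfrac12\big(b(Bf_i)c_jy_j-b(Bf_j)c_iy_i\big)\\
&-\tfrac1{2W}\big(b(\Gamma f_i)c_j-b(\Gamma f_j)c_i\big)-\tfrac12|V|^2c_ic_j\big(q(y_i+y_j)+q^2\big),
\end{align*}
which contains \eqref{static}. To obtain \eqref{cR}, multiply by $2c_ic_j$, sum over $i\ne j$, and use $(c_ic_j)^2=-1$ and $c_ic_jb(\xi)c_j=-b(\xi)c_i$.
\end{proof}

The connection $\hn$ is not metric. It nevertheless satisfies an integral formula with weight $W$.

\begin{Lemma}\label{integral}
Let $M\subset\Omega$ be a compact smooth domain on which $\hn$ is defined, with outward unit normal $\nu$. For every smooth section $s$ of $S$ over $M$,
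\[
\int_MW\big(|\hn s|^2-|\hat\cD s|^2+\langle\cR s,s\rangle\big)=\int_{\partial M}W\sum_{j=1}^{n-1}\langle c(\nu)c_j\hn_{e_j}s,s\rangle,
\]
where $e_1,\dots,e_{n-1}$ is an orthonormal frame of $\partial M$.
\end{Lemma}

\begin{proof}
Let $i\ne j$. The endomorphism $b(V)c_i$ is self-adjoint and anti-commutes with $c_ic_j$. The endomorphism $b(V)b_i$ commutes with $c_ic_j$, and its self-adjoint part is $\langle V,f_i\rangle=-e_i(\log W)$. Hence
\[
c_ic_jA(e_i)+A(e_i)^*c_ic_j=e_i(\log W)\,c_ic_j.
\]
The vector field $J=W\sum_{i\ne j}\langle c_ic_j\hn_{e_j}s,s\rangle e_i$ does not depend on the frame. In a frame that is parallel at a given point, the preceding identity yields
\[
\Div J=W\sum_{i\ne j}\big(\langle c_ic_j\hn_{e_i}\hn_{e_j}s,s\rangle+\langle c_ic_j\hn_{e_j}s,\hn_{e_i}s\rangle\big)=W\big(\langle\cR s,s\rangle+|\hn s|^2-|\hat\cD s|^2\big).
\]
Now apply the divergence theorem.
\end{proof}

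\subsection{Construction of a parallel spinor}

Since $\nabla w\ne0$ on $\partial D$, we can first choose $\Lambda>0$ large and then $w_0\in(0,\max w)$ small so that $G=\nabla^2w+\Lambda\,dw\otimes dw$ satisfies
\begin{equation}\label{collar}
\tr G\ge0\quad\text{and}\quad|\nabla w|^2\ge w_0(|G|+1)\qquad\text{on }\{0\le w\le w_0\}.
\end{equation}
The set $K=\Phi^{-1}(\{w\ge w_0\})$ is compact. It has non-empty interior because $\Phi$ is onto.

Let $\delta\in(0,w_0)$ be a small regular value of $w\circ\Phi$. Since $\Omega$ is connected, $K$ lies in a single component $M_\delta$ of $\Phi^{-1}(\{w\ge\delta\})$. The compact smooth domains $M_\delta$ exhaust $\Omega$ as $\delta\to0$. For $\varepsilon\in(0,\delta)$, we consider the connection \eqref{connection} on $M_\delta$ with
\begin{equation}\label{choice}
W=w-\delta+\varepsilon,\qquad q=\delta\,e^{\Lambda w}.
\end{equation}

\begin{Lemma}\label{error}
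If $\delta$ is small, then $\cR\ge0$ on $M_\delta\setminus K$ and $W\cR\ge-C\delta$ on $K$, where $C$ is independent of $\delta$ and $\varepsilon$.
\end{Lemma}

\begin{proof}
We have $0<W\le w$ on $M_\delta$. The function $w^2+|\nabla w|^2$ has a positive minimum on $\overline D$, so $n(W^2+|\nabla w|^2)\ge(n-1)(w^2+|\nabla w|^2)$ for small $\delta$. Proposition~\ref{algebra} and \eqref{admissible} give
\begin{equation}\label{main-term}
\kappa Q+2T(W^{-1}Lw)\ge\frac2W\left(\lambda(Lw)-\frac{(n-1)W|Lw|^2}{W^2+|\nabla w|^2}\right)N\ge0.
\end{equation}
In Lemma~\ref{curvature} we have $WB=Lw-(\delta-\varepsilon)\id$ and $\Gamma=qG$. By Proposition~\ref{algebra}, $Z(G)\ge\tr G-|G|N$. Using \eqref{basic}, \eqref{cR}, and \eqref{main-term}, we find
\[
\frac{2}{n-1}\,W\cR\ge\left(q\,\frac{|\nabla w|^2}{W}-q|G|-\delta\right)N+q\tr G.
\]
Since $\delta\le q\le C\delta$, the right-hand side is at least $-C\delta$ everywhere. Outside $K$ we have $W\le w_0$, so it is non-negative there by \eqref{collar}.
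\end{proof}

\begin{Proposition}\label{almost}
For each small regular value $\delta$, there are $\varepsilon\in(0,\delta)$ and a smooth section $s$ of $S$ over $M_\delta$ such that
\[
\int_K|s|^2=1,\qquad\int_{M_\delta}W|\hn s|^2\le C\delta.
\]
\end{Proposition}

\begin{proof}
Let $\eta=-\nabla w/|\nabla w|$ be the outward unit normal of the ball $\{w\ge\delta\}$. Along $\partial M_\delta$ we consider the self-adjoint involution $\chi=b(\eta)c(\nu)$. Fix a regular value $z\in\{w>w_0\}$ of $\Phi$. We can extend $\eta$ to a vector field on $\{w\geq\delta\}$ whose only zero is a non-degenerate zero at $z$. Since $\Phi^{-1}(z)\subset M_\delta$, its pull-back is a section of $E$ over $M_\delta$ whose signed number of zeros is $\deg\Phi\ne0$. By Proposition~\ref{index}, the Dirac operator with boundary condition $\chi s=s$ has positive index on one of the bundles $S^\pm$. The operator $\hat\cD$ differs from it by an odd term of order zero. So, for every $\varepsilon$, there is a smooth section $s\not\equiv0$ with
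\[
\hat\cD s=0\ \text{ on }M_\delta,\qquad\chi s=s\ \text{ on }\partial M_\delta.
\]

We claim that the boundary term in Lemma~\ref{integral} has non-positive real part if $\varepsilon$ is small. Let $e_j$ be tangent to $\partial M_\delta$. Then $\nabla_{e_j}s=\chi\nabla_{e_j}s+(\nabla_{e_j}\chi)s$, and $\chi$ anti-commutes with $c(\nu)c_j$. Hence
\[
\langle c(\nu)c_j\nabla_{e_j}s,s\rangle=\tfrac12\langle c(\nu)c_j(\nabla_{e_j}\chi)s,s\rangle.
\]
This is bounded by $C(\delta)|s|^2$, with a constant that does not depend on $\varepsilon$. On the other hand, $V=|V|\eta$ on $\partial M_\delta$, so
\[
c(\nu)c_jA(e_j)=-\tfrac12|V|\,\chi\,(1+q-b_jc_j).
\]
Since $b_jc_j\le1$ and $W=\varepsilon$ on $\partial M_\delta$, it follows that
\[
\re\langle c(\nu)c_jA(e_j)s,s\rangle\le-\frac{q|V|}2|s|^2\le-\frac{\delta|\nabla w|}{2\varepsilon}|s|^2.
\]
This proves the claim.

For such an $\varepsilon$, Lemmas~\ref{integral} and~\ref{error} give $\int_{M_\delta}W|\hn s|^2\le C\delta\int_K|s|^2$. If the last integral were zero, then $s$ would be $\hn$-parallel and would vanish somewhere, hence everywhere. So we can normalize $s$.
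\end{proof}

\begin{Corollary}\label{parallel}
Let $\hn$ be the connection \eqref{connection} with $W=w$ and $q=0$. There is a nowhere vanishing section $s\in C^\infty(\Omega,S)$ with $\hn s=0$.
\end{Corollary}

\begin{proof}
On each compact connected smooth domain $M\supset K$, all sections satisfy
\[
\|s\|_{H^1(M)}\le C(M)\big(\|\hn s\|_{L^2(M)}+\|s\|_{L^2(K)}\big).
\]
Otherwise, Rellich's theorem would produce a non-zero parallel section that vanishes on the interior of $K$. Now apply Proposition~\ref{almost} to a sequence of regular values $\delta_k\to0$. On $M$, the connections defined by \eqref{choice} converge uniformly to $\hn$, and the weights converge uniformly to $w>0$. Hence the resulting sections $s_k$ are bounded in $H^1(M)$, and $\hn s_k\to0$ in $L^2(M)$. A subsequence converges weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$ to a section $s$ with $\hn s=0$ and $\int_K|s|^2=1$. Being parallel and non-trivial, $s$ is smooth and has no zeros.
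\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
Let $s$ be as in Corollary~\ref{parallel}. Then $\hat R_{ij}s=0$, and so $\cR s=0$.

Suppose that $\lambda(Lw)>0$. By \eqref{cR}, \eqref{admissible}, and the first inequality in \eqref{main-term} with $W=w$,
\[
0=4\re\langle\cR s,s\rangle\ge\frac{2\lambda(Lw)}{nw}\langle Ns,s\rangle\ge\frac{2\lambda(Lw)}{nw}\sum_i(1-\mu_i)|s|^2.
\]
Thus all $\mu_i$ equal $1$. A proper local isometry is a covering, and $D$ is simply connected. Hence $\Phi$ is an isometry.

Suppose that $Lw=0$. Then \eqref{cR} gives $\langle Qs,s\rangle=0$, so $y_iy_js=0$ for $i\ne j$. Fix a point $p$. The endomorphism $c_i$ anti-commutes with $\sigma_i$ and commutes with the other $\sigma_j$. So there is a unit spinor $s_0$ fixed by all $\sigma_i$, and the $2^n$ spinors $c_{i_1}\cdots c_{i_k}s_0$, $i_1<\dots<i_k$, form an orthonormal basis of $S_p$ consisting of joint eigenvectors of the $y_i$. On such a spinor, the eigenvalues of $y_{i_1},\dots,y_{i_k}$ are at least $1$. It follows that
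\[
s(p)=\big(\alpha+c(X)+\sqrt{-1}\,c(Y)\big)s_0
\]
with $\alpha\in\mathbb C$ and $X,Y\in T_p\Omega$ not all zero. For $i\neq j$, the endomorphism $F_{ij}+\frac12c_ic_j$ is Clifford multiplication by a real $2$-form $\omega$, and it annihilates $s(p)$ by \eqref{static}. In view of the basis above, $\omega\cdot(\alpha+X+\sqrt{-1}\,Y)=0$ in the complexified Clifford algebra of $T_p\Omega$. Separating even and odd parts, and then real and imaginary parts, we get $\alpha\,\omega=\omega\cdot X=\omega\cdot Y=0$. Non-zero real vectors are invertible, so $\omega=0$. Thus $g$ has constant curvature $1$.
\end{proof}

\subsection{Propagation of rigidity}

The results of this subsection do not use spinors.

\begin{Lemma}\label{continuation}
Let $g=g_0+h$ be a metric near a point $z\in S^n$ with $h\ge0$ and $R_g\ge n(n-1)$. Let $u$ be a smooth function near $z$ with $\lambda(\nabla^2u)>0$. If $h$ vanishes on $\{u>u(z)\}$, then $h$ vanishes near $z$.
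\end{Lemma}

\begin{proof}
All operations refer to $g_0$. Choose $\tau,r,a>0$ so that $\tilde u=u-u(z)-\tau\,d(\cdot,z)^2$ satisfies $\lambda(\nabla^2\tilde u)\ge a$ on a closed ball $\overline B_r(z)$ contained in the domain of $g$. Since $h$ is bounded in $C^2$ on this ball,
\[
R_g-n(n-1)=\Div\Div h-\Delta\tr h+O\big(|h|+|\nabla h|^2\big).
\]
A smooth function $f\ge0$ satisfies $|df|^2\le Cf$ on compact subsets of its domain; this is Glaeser's inequality \cite{Glaeser}. We apply it to $h(X,X)$, where $X$ runs through the coordinate vector fields and their pairwise sums. We obtain $|h|+|\nabla h|^2\le C\tr h$, and hence the linear inequality
\begin{equation}\label{linear}
\Delta\tr h-\Div\Div h\le C\tr h\qquad\text{on }B_r(z).
\end{equation}

Let $0<t<\tau r^2$ and $\varphi=(\tilde u+t)_+^3$. On the support of $h$ we have $\tilde u\le-\tau\,d(\cdot,z)^2$. Thus the supports of $\varphi$ and $h$ meet in a compact subset of $B_r(z)$, on which $\tilde u+t\le t$. Since $\nabla^2\varphi\ge3(\tilde u+t)_+^2\nabla^2\tilde u$, multiplying \eqref{linear} by $\varphi$ and integrating by parts gives
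\[
3a\int(\tilde u+t)_+^2\tr h\le\int\big\langle(\Delta\varphi)g_0-\nabla^2\varphi,h\big\rangle\le C\int\varphi\tr h\le Ct\int(\tilde u+t)_+^2\tr h.
\]
If $Ct<3a$, this forces $h=0$ on the neighborhood $\{\tilde u>-t\}$ of $z$.
\end{proof}

\begin{Proposition}\label{sweep}
Let $U\subset S^n$ be open, let $-\infty\le t_-<t_0$, and let $u\colon U\to(t_-,\infty)$ be smooth. Assume that $\{u\ge t\}$ is compact for every $t>t_-$, and that $\lambda(\nabla^2u)>0$ on $\{u\le t_0\}$. Let $(\Omega,g)$ be a connected $n$-manifold without boundary with $R_g\ge n(n-1)$, and let $\Phi\colon\Omega\to U$ be smooth, proper, and $1$-Lipschitz. If $\Phi$ is a local isometry on some component of $\{u\circ\Phi>t_0\}$, then $\Phi$ is a local isometry on $\Omega$.
\end{Proposition}

\begin{proof}
We begin with two facts about a point $z$ with $t=u(z)\le t_0$. The Hessian of $u$ at $z$ has at least two positive eigenvalues, so $z$ is not a local maximum. Moreover, $z$ has arbitrarily small neighborhoods that meet $\{u>t\}$ in a connected set. This is clear if $du(z)\ne0$. Otherwise, the Morse lemma with parameters provides coordinates $(\xi,\xi')\in\R^2\times\R^{n-2}$ in which $u-t=|\xi|^2+f(\xi')$ with $f(0)=0$. Take a neighborhood $\{|\xi|<r,\ |\xi'|<r'\}$ on which $|f|<r^2/4$. By increasing $|\xi|$, each point of $\{u>t\}$ in it can be moved within $\{u>t\}$ to the connected subset where $|\xi|>r/2$.

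Let $h=g-\Phi^*g_0$, and fix a point $p_0$ in the given component. For $t\in(t_-,t_0]$, let $\Omega_t$ be the component of $\{u\circ\Phi>t\}$ containing $p_0$. Let $I$ be the set of all such $t$ for which $h=0$ on $\Omega_t$. Then $I$ is an interval containing $t_0$. It is closed in $(t_-,t_0]$, because $\Omega_t=\bigcup_{t'>t}\Omega_{t'}$ for $t<t_0$. The sets $\Omega_t$ exhaust $\Omega$, so it suffices to show that $I$ has no smallest element.

Let $t\in I$ and $p\in\partial\Omega_t$. Then $u(\Phi(p))=t$ and $h(p)=0$. In particular, $\Phi$ is a diffeomorphism near $p$. By the second fact above, $\Omega_t$ coincides with $\{u\circ\Phi>t\}$ near $p$. Lemma~\ref{continuation} now shows that $h=0$ near $p$. Hence the compact set $\overline\Omega_t$ has an open neighborhood $O$ such that $h=0$ on $O$ and $O\cap\{u\circ\Phi>t\}=\Omega_t$. By the first fact, $u\circ\Phi<t$ on $O\setminus\overline\Omega_t$. Choose an open set $O'$ with $\overline\Omega_t\subset O'\Subset O$. If $t'<t$ is close to $t$, then $u\circ\Phi<t'$ on $\partial O'$. Therefore $\Omega_{t'}\subset O'$, and $t'\in I$.
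\end{proof}

We can now finish the proof of Theorem~\ref{caps}. For $\rho=\frac\pi2$, apply Proposition~\ref{key} with $w=\ell$. For $\rho>\frac\pi2$, choose $a\in(0,-\cos\rho)$ so small that $w=\ell+a$ is admissible, and let $D=\{w>0\}$. Each component of $\Phi^{-1}(D)$ maps properly to $D$, and the degrees add up to $\deg\Phi$. Since $Lw=a\,g_0$, Proposition~\ref{key} shows that one component is mapped isometrically onto $D$. We apply Proposition~\ref{sweep} with $u=\ell$, $t_-=\cos\rho$, and $t_0=-a$, which is possible because $\nabla^2\ell=-\ell g_0$. Thus $\Phi$ is a proper local isometry to the simply connected set $U_\rho$, and hence an isometry. \qed

\section{Proof of Theorem~\ref{punctures}}

After a rotation, we may assume that $\Sigma\subset\{\ell\le0\}$. The set $S^n\setminus\Sigma$ is connected and simply connected. To see this, regard $\Sigma$ as a compact subset of $\R^n$ by stereographic projection. Since $\cH^{n-2}(\Sigma)=0$, almost every translate of a given smooth path or smooth $2$-disk misses $\Sigma$.

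\begin{Lemma}\label{potential}
There is an upper semicontinuous function $\psi\colon S^n\to[-\infty,0]$ of class $W^{2,1}$ such that
\begin{itemize}
\item $\psi=-\infty$ on $\Sigma$,
\item $\psi$ is smooth on $S^n\setminus\Sigma$ and satisfies $\lambda(L\psi)\ge-1$ there.
\end{itemize}
\end{Lemma}

\begin{proof}
Choose a smooth function $k\colon(0,\pi]\to(-\infty,0]$ which is constant near $\pi$ and satisfies $k'(\theta)=\theta^{2-n}(1+\theta)$ near $0$. For $p\in S^n$, let $k_p=k(\theta)$, where $\theta=d(\cdot,p)$. The Hessian of $k_p$ has the eigenvalues $k''$ and $k'\cot\theta$, the latter with multiplicity $n-1$. Hence $k_p\in W^{2,1}$, and for small $\theta$
\[
\lambda(Lk_p)=k''+(n-2)k'\cot\theta+(n-1)k=\theta^{2-n}+O\big(\theta^{3-n}|\log\theta|\big).
\]
So $\lambda(Lk_p)\ge-C$ on $S^n\setminus\{p\}$. Since $\lambda$ is concave and homogeneous, it suffices to find a finite measure $\mu$ on $\Sigma$ with $\int k_p\,d\mu(p)=-\infty$ on $\Sigma$. A small multiple of this integral is then the desired function.

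If $\Sigma$ is finite, we take the counting measure. Otherwise $n\ge4$, and the existence of $\mu$ is Evans' theorem (cf.\ \cite[Chapter~III]{Landkof}), whose proof we recall. Since $\cH^{n-3}(\Sigma)<\infty$, every probability measure on $\Sigma$ has infinite energy for the kernel $|x-y|^{3-n}$, see \cite[Theorem~8.7]{Mattila}. Let $p_1,\dots,p_m\in\Sigma$ minimize $\sum_{i\ne j}|p_i-p_j|^{3-n}$. Denote the minimum by $I_m$, and let $\mu_m=\frac1m\sum_j\delta_{p_j}$. Then $I_m/m^2\to\infty$, for otherwise a weak limit of the $\mu_m$ would have finite energy. Replacing $p_i$ by $x\in\Sigma$ and summing over $i$, we find $(m-1)\sum_j|x-p_j|^{3-n}\ge I_m$. Thus the potential of $\mu_m$ is at least $I_m/m^2$ on $\Sigma$. We take $\mu=\sum_l2^{-l}\mu_{m_l}$, where $I_{m_l}/m_l^2\ge2^l$.
\end{proof}

Let $\varphi$ be a smooth probability density on $\mathrm{SO}(n+1)$, and define
\[
v(x)=1+\int_{\mathrm{SO}(n+1)}\psi(Ax)\,\varphi(A)\,dA.
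\]
This function is smooth on $S^n$. Since $\psi\in W^{2,1}$ and $L$ commutes with rotations, the concavity of $\lambda$ gives
\[
\lambda(Lv)\ge(n-1)-1\ge1.
\]
Since $\psi<-1$ near $\Sigma$, we can arrange that $v<0$ on $\Sigma$ by taking $\varphi$ supported near the identity.

Fix $a>0$ so small that $w=\ell+av$ is admissible. Then $\lambda(Lw)\ge a$, and $w<0$ on $\Sigma$. In particular, $D=\{w>0\}$ lies in the target of $\Phi$. Some component $\Omega'$ of $\Phi^{-1}(D)$ maps to $D$ with non-zero degree. By Proposition~\ref{key}, $\Phi\colon\Omega'\to D$ is an isometry.

Next, let $u=w+\tau\psi$ on $S^n\setminus\Sigma$, where $\tau\in(0,a)$ is so small that $u$ is positive somewhere. The superlevel sets of $u$ are compact, because $u\to-\infty$ at $\Sigma$. Moreover,
\[
\lambda(\nabla^2u)=\lambda(Lu)-(n-1)u\ge a-\tau>0\qquad\text{on }\{u\le0\}.
\]
Since $\{u>0\}\subset D$, some component of $\{u\circ\Phi>0\}$ lies in $\Omega'$. Proposition~\ref{sweep}, with $t_-=-\infty$ and $t_0=0$, shows that $\Phi$ is a local isometry on all of $\Omega$. As $\Phi$ is proper and $S^n\setminus\Sigma$ is simply connected, $\Phi$ is an isometry. \qed

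\section{Proof of Theorem~\ref{counter}}

For a metric $g$, we write $\mathcal B(g)=\{R_g\le n(n-1)\}$. The next lemma shrinks this set at the price of finitely many punctures. We remove many small balls, raise the scalar curvature on their complement by a small conformal change, and collapse each ball to a point. The superposition of conformal factors over a fine net is in the spirit of Lohkamp \cite{Lohkamp}.

\begin{Lemma}\label{flexible}
Let $n\geq 2$, and let $g>g_0$ be a metric on an open set $O\subset S^n$. Let $K\subset O$ be compact, and let $O'\Subset O$ be an open neighborhood of $K$. There are a finite set $P\subset K$, an open neighborhood $O''$ of $K$, and a metric $g'>g_0$ on $O\setminus P$ such that $g'=g$ outside $O'$ and $\mathcal B(g')\subset\mathcal B(g)\setminus O''$.
\end{Lemma}

\begin{proof}
Distances and derivatives refer to $g$. Fix $\gamma\in(0,\frac1{10})$ such that $(1-5\gamma)^2g>g_0$ on $O'$. Let $f(r)=e^{-m/(3-r)}$ for $r<3$ and $f(r)=0$ for $r\ge3$. If $m$ is large, then
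\[
f''\ge\Big(\frac n\gamma+1\Big)|f'|+f\qquad\text{on }[0,\infty).
\]
For small $\varepsilon>0$, let $P$ be a maximal $\varepsilon$-separated subset of $K$. Put $r_p=\varepsilon^{-1}d(\cdot,p)$ and $O''=\bigcup_{p\in P}\{r_p<2\}$. On $O_\varepsilon=O\setminus\bigcup_{p\in P}\{r_p\le\gamma\}$ we define
\[
\varphi=\varepsilon^{3/2}\sum_{p\in P}f(r_p),\qquad\Theta=\sum_{p\in P}\big(f+|f'|\big)(r_p).
\]
The balls $\{r_p\le3\}$ lie in $O'$ and have bounded overlap. So $\Theta\le C$, uniformly in $\varepsilon$. Furthermore, $\Theta\ge f(2)$ on $O''\cap O_\varepsilon$. On these balls we have $0\le\Delta d(\cdot,p)\le n/d(\cdot,p)$, and therefore
\[
0\le\varphi\le\varepsilon^{3/2}\Theta,\qquad|\nabla\varphi|\le\varepsilon^{1/2}\Theta,\qquad\Delta\varphi\ge\varepsilon^{-1/2}\Theta.
\]
For small $\varepsilon$, the metric $\tilde g=e^{-2\varphi}g$ on $O_\varepsilon$ thus satisfies
\[
R_{\tilde g}=e^{2\varphi}\big(R_g+2(n-1)\Delta\varphi-(n-1)(n-2)|\nabla\varphi|^2\big)\ge R_g+\varepsilon^{-1/2}\Theta.
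\]
In particular, $R_{\tilde g}\ge R_g$ everywhere, and $R_{\tilde g}>n(n-1)$ on $O''\cap O_\varepsilon$.

Choose a smooth function $\alpha$ on $[0,\infty)$ with $\alpha(0)=\gamma$, $1-4\gamma\le\alpha'\le1$, and $\alpha(r)=r$ for $r\ge\frac13$. Note that $\alpha(r)\ge r$. Let $\Psi\colon O\setminus P\to O_\varepsilon$ be the diffeomorphism which acts radially by $r_p\mapsto\alpha(r_p)$ on the disjoint balls $\{r_p<\frac12\}$ and is the identity elsewhere. With respect to the Euclidean metric in normal coordinates, the singular values of $d\Psi$ are at least $1-4\gamma$. Hence $g'=\Psi^*\tilde g$ satisfies $g'\ge(1-5\gamma)^2g>g_0$ on $O'\setminus P$ if $\varepsilon$ is small. Since $\Psi$ only moves points within $O''$, the metric $g'$ has the required properties.
\end{proof}

\subsection{Proof of part (i)}

Let $\varphi$ be a positive smooth function on $S^n$ which equals $\ell-\frac12\cos\rho$ near $\overline U_\rho$. There $\Delta\varphi+n\varphi=-\frac n2\cos\rho<0$. For $t>0$, the metric $g=e^{2t\varphi}g_0$ satisfies $g>g_0$ and
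\[
R_g=n(n-1)-2(n-1)\,t\,(\Delta\varphi+n\varphi)+O(t^2).
\]
So $\mathcal B(g)$ is disjoint from $\overline U_\rho$ if $t$ is small. We apply Lemma~\ref{flexible} with $O=S^n$ and $K=\mathcal B(g)$, and take $\Sigma=P$. \qed

\subsection{Proof of part (ii)}

We may assume that $d<n-2$. Let $S^{n-1}=\{\ell=0\}$ and $O=\{\ell<0\}$. We first remove a set from the equator so that the rest is a stable minimal hypersurface.

\begin{Lemma}\label{stable}
There are a compact set $\Sigma_0\subset S^{n-1}$ with $\cH^d(\Sigma_0)=0$ and a smooth function $v>0$ on $S^{n-1}\setminus\Sigma_0$ such that $\Delta v+(n-1)v<0$.
\end{Lemma}

\begin{proof}
Take a compact set $\Sigma_1\subset S^{n-1}$ whose Hausdorff dimension lies in $(n-3,d)$. By Frostman's lemma \cite[Theorem~8.8]{Mattila}, it carries a probability measure $\mu$ with $\mu(B_r(x))\le Cr^{d'}$ for some $d'>n-3$. The Green function of $S^{n-1}$ has a singularity of order $\theta^{3-n}$, or $\log\theta$ if $n=3$. Hence the solution of $\Delta f=\mathrm{vol}(S^{n-1})\,\mu-1$ with mean value zero is continuous. The average of $f\circ A$ over $A\in\mathrm{SO}(n)$ vanishes. Approximating it by a Riemann sum, we obtain a finite convex combination $\bar f$ of rotated copies of $f$ with $|\bar f|<\frac1{2n}$. Let $\Sigma_0$ be the union of the corresponding copies of $\Sigma_1$, and let $v=\bar f+\frac1{2n}$. Then $0<v<\frac1n$, and $\Delta v=-1$ outside $\Sigma_0$.
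\end{proof}

Let $(x,r)\in S^{n-1}\times(-\frac\pi2,\frac\pi2)$ be Fermi coordinates around the equator, with $r>0$ on $O$. For $x\notin\Sigma_0$, put $t=r/v(x)$ and $\nu=\nabla t/|\nabla t|$. Let $H=\Div\nu$ and $\mathrm{II}$ be the mean curvature and the second fundamental form of the level sets of $t$. On $\{t=0\}$ we have $H=0$ and
\[
\nu(H)=-v^{-1}\big(\Delta v+(n-1)v\big)>0.
\]
So $S^{n-1}\setminus\Sigma_0$ has an open neighborhood $U$ in $S^n\setminus\Sigma_0$ on which $\nu(H)>0$ and $H$ has the sign of $t$.

Let $\zeta=\zeta(t)\in[0,1)$ be smooth, with $\zeta=0$ for $t\le0$ and $\zeta'>0$ for $t>0$. On $U$ we define
\[
g_1=g_0+\frac{\zeta}{1-\zeta}\,\nu^\flat\otimes\nu^\flat.
\]
The Gauss equation and the variation formula for $H$ give
\[
R=R_t-2\,|\nabla t|\,\Delta_t\big(|\nabla t|^{-1}\big)-2\nu(H)-H^2-|\mathrm{II}|^2,
\]
where $R_t$ and $\Delta_t$ are intrinsic to the level sets. When we pass from $g_0$ to $g_1$, the first two terms do not change, while $\nu$, $H$, and $|\mathrm{II}|$ are multiplied by $\sqrt{1-\zeta}$. Hence
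\[
R_{g_1}=n(n-1)+\zeta\big(2\nu(H)+H^2+|\mathrm{II}|^2\big)+H\,\nu(\zeta),
\]
which exceeds $n(n-1)$ on $U\cap O$.

Let $\{\varphi_j\}$ be a locally finite partition of unity on $U\cap O$ with compact supports. If $\varepsilon_j>0$ tends to zero fast enough, then $g_2=(1+\sum_j\varepsilon_j\varphi_j)g_1$ is smooth on $U$, equals $g_0$ on $U\setminus O$, and satisfies $g_2>g_0$ and $R_{g_2}>n(n-1)$ on $U\cap O$. Interpolating between $g_2$ and $2g_0$ on $O$, we obtain a metric $g_3$ on $S^n\setminus\Sigma_0$ such that $g_3=g_0$ outside $O$, $g_3>g_0$ on $O$, and $g_3=g_2$ near $S^{n-1}\setminus\Sigma_0$.

The set $\mathcal B(g_3|_O)$ is closed in $S^n\setminus\Sigma_0$. We cover it by compact sets $K_j$ with open neighborhoods $O_j\Subset O$ that form a locally finite family in $S^n\setminus\Sigma_0$. We then apply Lemma~\ref{flexible} repeatedly, starting from $g_3|_O$. At step $j$, we take $K=K_j\cap\mathcal B(g)$ for the current metric $g$, and we choose $O'\subset O_j$. This set $K$ is compact, because $\mathcal B(g)$ stays away from the earlier punctures. Near each point of $S^n\setminus\Sigma_0$, the metric changes only finitely often.

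Let $P$ be the set of all punctures. It is countable and can accumulate only at $\Sigma_0$. So $\Sigma=\Sigma_0\cup P$ is a compact subset of $\{\ell\le0\}$ with $\cH^d(\Sigma)=0$. The limiting metric $g$ is smooth on $S^n\setminus\Sigma$ and equals $g_0$ outside $O$. On $O\setminus P$ it satisfies $g>g_0$ and $R_g>n(n-1)$. \qed

\appendix

\section{Estimates for the curvature term}

We work at a point, with the notation of \eqref{NQ}.

\begin{Proposition}\label{algebra}
Let $B$ be a symmetric endomorphism of $E_p$, and let $\kappa>0$. Then $Z(B)\ge\tr B-|B|N$, and
\[
\kappa Q+2T(B)\ge2\left(\lambda(B)-\frac{(n-1)|B|^2}{\kappa}\right)N.
\]
\end{Proposition}

\begin{proof}
Let $\xi_1,\dots,\xi_n$ be an orthonormal eigenbasis of $B$, with eigenvalues $\lambda_1\le\dots\le\lambda_n$. The endomorphisms $Y_k=1-b(\xi_k)c(d\Phi^*\xi_k)$ are non-negative, because the adjoint $d\Phi^*$ has norm at most $1$. We have $\sum_kY_k=N$ and $\sum_k\lambda_kY_k=\tr B-Z(B)$. Therefore
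\begin{equation}\label{Z}
\lambda_1N\le\tr B-Z(B)\le\lambda_nN.
\end{equation}
This proves the first assertion.

For the second, let $\check B=(\tr B)\,\id-B$ and $\beta_i=b(\bar e_i)$, and take matrix entries in the basis $\bar e_i$. Since $\mu_ic_i=\beta_i(1-y_i)$,
\[
Z(\check B)=\sum_{i,k}\check B_{ik}\beta_k\beta_i(1-y_i),\qquad T(B)=\sum_{i\ne j}\sum_kB_{ik}\beta_k\beta_i(1-y_i)y_j.
\]
By the symmetry of $B$, we have $\sum_{i,k\ne j}B_{ik}\beta_k\beta_i=\check B_{jj}$ for each $j$. So the terms of $T(B)$ with $k\ne j$ add up to
\[
\sum_j\check B_{jj}y_j-\sum_{i\ne j}b(\eta_{ij})\beta_iy_iy_j,\qquad\text{where }\eta_{ij}=\sum_{k\ne j}B_{ik}\bar e_k.
\]
The sum $\sum_{i\ne j}B_{ij}\beta_j\beta_i(1-y_i)(1-y_j)$ vanishes by antisymmetry. So the terms with $k=j$ add up to $-\sum_{i\ne j}\check B_{ij}\beta_j\beta_i(1-y_i)$. Altogether,
\[
T(B)=\tr\check B-Z(\check B)-\sum_{i\ne j}b(\eta_{ij})\beta_iy_iy_j.
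\]
By \eqref{Z}, $\tr\check B-Z(\check B)\ge\lambda(B)N$. The endomorphism $b(\eta_{ij})\beta_i$ has norm at most $|B|$ and commutes with $y_j$. Since $y_i^2\le2y_i$, it follows that
\[
\big|\langle b(\eta_{ij})\beta_iy_iy_js,s\rangle\big|\le|B|\,\big|y_iy_j^{1/2}s\big|\,\big|y_j^{1/2}s\big|\le\frac\kappa2\langle y_iy_js,s\rangle+\frac{|B|^2}\kappa\langle y_js,s\rangle.
\]
Summing over $i\ne j$ completes the proof.
\end{proof}

\section{An index formula}

The formula below is known; versions of it are used in \cite{Lott,WX3}. We include a proof by Witten's deformation \cite{Witten}, which does not depend on the parity of $n$.

Let $M$ be a compact Riemannian spin $n$-manifold with outward unit normal $\nu$. Let $E\to M$ be a Euclidean spin vector bundle of rank $n$ with a metric connection. Define $S=S^+\oplus S^-$, $c$, and $b$ as in Section~2, and let $\cD=\sum_ic_i\nabla_{e_i}$. Let $\xi$ be a section of $E$ with non-degenerate zeros and with $|\xi|=1$ on $\partial M$. Put $\chi=b(\xi)c(\nu)$ on $\partial M$.

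\begin{Proposition}\label{index}
The boundary condition $\chi s=s$ is elliptic for $\cD$. With this condition, the operators $\cD|_{S^+}$ and $\cD|_{S^-}$ have opposite indices. Up to sign, these indices equal the signed number of zeros of $\xi$.
\end{Proposition}

\begin{proof}
The involution $\chi$ preserves $S^\pm$. It anti-commutes with $c(\nu)c(X)$ for $X$ tangent to $\partial M$, so the boundary condition is elliptic. It also anti-commutes with $c(\nu)$, so the two boundary value problems are adjoint to each other. See \cite[Sections~7 and~8]{BB} for the resulting Fredholm and regularity theory.

Near each zero of $\xi$, choose an orthonormal frame $\bar e_i$ of $E$ and write $\xi=\sum_ix_i\bar e_i$. The functions $x_i$ are local coordinates. Without changing the index, we deform the metric and the connection so that, near the zero, the frame $e_i=\partial/\partial x_i$ is orthonormal and the $\bar e_i$ are parallel.

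The operator $\cD_t=\cD+t\,b(\xi)$ is odd and self-adjoint. If $\chi s=s$ on $\partial M$, then integration by parts gives
\[
\int_M|\cD_ts|^2=\int_M\Big(|\cD s|^2+t^2|\xi|^2|s|^2+t\sum_i\langle c_ib(\nabla_{e_i}\xi)s,s\rangle\Big)+t\int_{\partial M}|s|^2.
\]
Hence $\|\cD_ts\|^2\ge2t\|s\|^2$ for large $t$, provided that $s$ vanishes on a fixed neighborhood of the zeros. Near a zero,
\[
\cD_t^2=-\Delta+t^2|x|^2-t\sum_i\sigma_i,\qquad\sigma_i=b(\bar e_i)c_i.
\]
On $\R^n$, the kernel of this operator is spanned by $e^{-t|x|^2/2}s_0$, where $\sigma_is_0=s_0$ for all $i$. The rest of its spectrum lies in $[2t,\infty)$.

Let $m_\pm$ be the number of zeros at which $s_0\in S^\pm$. Choose cutoff functions $\varphi_\alpha$ with $\sum_\alpha\varphi_\alpha^2=1$, one supported near each zero and one supported away from the zeros. Then
\[
\|\cD_ts\|^2\ge\sum_\alpha\|\cD_t(\varphi_\alpha s)\|^2-C\|s\|^2.
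\]
So $\|\cD_ts\|^2\ge(2t-C)\|s\|^2$ on a subspace of codimension $m_\pm$ in the domain of $\cD_t|_{S^\pm}$. On the other hand, the cut-off Gaussians span a subspace of dimension $m_\pm$ on which $\|\cD_ts\|=o(1)\|s\|$ as $t\to\infty$. By the min-max principle, $\cD_t^2|_{S^\pm}$ has exactly $m_\pm$ eigenvalues in $[0,1]$ for large $t$. The non-zero eigenvalues on $S^+$ and $S^-$ agree, so the index of $\cD|_{S^+}$ is $m_+-m_-$.

Finally, up to a sign that depends only on $n$, the grading of $S$ at a zero of $\xi$ equals $\sigma_1\cdots\sigma_n$ times the orientation of the basis $e_1,\dots,e_n,\bar e_1,\dots,\bar e_n$. This orientation is the sign of the zero, and the assertion follows.
\end{proof}

\end{document}
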